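\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,bm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bg}{\bm g}
\newcommand{\bK}{\bm K}
\newcommand{\bR}{\bm R}
\newcommand{\bT}{\bm T}
\newcommand{\bV}{\bm V}
\newcommand{\bZ}{\bm Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Eigenvalues of the random Green's matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-Hermitian matrix with off-diagonal entries $e^{ik|x_i-x_j|}/(k|x_i-x_j|)$, where $x_1,\dots,x_N$ are independent random points in space. Its eigenvalues give the collective frequency shifts and decay rates of a cloud of point scatterers. We prove that their empirical distribution has a deterministic limit as $k\to\infty$ with $N/k^2$ fixed, that is, at any fixed optical thickness. The limit is characterized by a nonlinear transport problem. No noise is added to the matrix. The analysis treats the cloud as an imaging array, whose point spread function controls the singular values down to a polynomial scale. The smaller singular values are handled by showing that reciprocity prevents approximate null vectors from surviving small displacements of the scatterers.
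\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Identical atoms that share an excitation do not decay independently. In the scalar dipole model their collective modes are the eigenvectors of the {\em Green's matrix}, whose entries are the values of the outgoing Helmholtz Green function between pairs of atoms. The same matrix governs multiple scattering by point scatterers and the threshold of random lasers. We consider a random cloud that is many wavelengths across and has a fixed optical thickness. The question is whether the eigenvalues have a limiting distribution in the complex plane, and what that distribution is.

The spectrum was explored numerically by Rusek, Mostowski and Or\l owski \cite{RMO} and by Skipetrov and Goetschy \cite{SG}. The closest earlier work is the theory of Goetschy and Skipetrov \cite{GS1}, reviewed in \cite{GS2}. It gives approximate equations for the eigenvalue density after replacing certain correlated random matrices by Gaussian ones. Rigorous results on Euclidean random matrices, such as those of Bordenave \cite{Bor}, concern Hermitian matrices in other regimes. Recently Angelone, Cunden, Facchi and Viggiano \cite{ACFV} treated the imaginary part of the Green's matrix as $N\to\infty$ at fixed wavenumber. To our knowledge, even the existence of a limit at fixed optical thickness has been open. We prove that it exists and we identify it.

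Our starting point is the analysis of Kirchhoff imaging by Cassier and Guevara Vasquez \cite{CGV}. They express a matrix valued image through the point spread function of an array, and they show by integrating by parts that this function decays away from the diagonal. As a result, the linear system that couples well separated dipoles is almost diagonal. We apply this idea with the cloud itself as the array. The field that returns to a scatterer is then a matrix valued Kirchhoff image, and the decay of the point spread function makes this image nearly deterministic. A second decoupling, between narrow beams sent from one scatterer to another, gives a lower bound on the rank of the Green function.

As usual for non-Hermitian matrices, we follow Girko's method (see \cite{BC}), and the main difficulty is to control the smallest singular values. The standard tools need independent entries, whereas here $N^2$ entries depend on only $3N$ real variables. We show instead that a determinant that is too small would produce approximate null vectors that persist when the scatterers are moved. This would force the Green function to have low rank.

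Several ingredients are borrowed. Discarding small singular values and restoring them one at a time is in the spirit of \cite{SSS}. We also use submatrices of maximal volume \cite{GT}, the large values argument of Hal\'asz and Montgomery \cite{Mon}, complex source points \cite{Des}, the ray argument of \cite{BG} for Remez inequalities, and the fixed point method of \cite{HRS}. Our transport problem is of Eilenberger type. Equations of this type were derived by field theoretic methods for transmission eigenvalues in \cite{GG}.

The main result is stated in section~\ref{sec:main}. Singular values are studied in section~\ref{sec:sv} and the determinant in section~\ref{sec:det}. The two are combined in section~\ref{sec:proof}, and section~\ref{sec:future} lists some questions that remain.

\section{The eigenvalue problem}\label{sec:main}

We define the model in section~\ref{sec:model}. The transport problem and the limit law are in section~\ref{sec:law}.

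\subsection{Mathematical formulation}\label{sec:model}

Lengths are measured in units of the size of the cloud. Let $\rho$ be a bounded probability density on $\R^3$ with compact support and bounded variation, so that $\|\rho(\cdot+e)-\rho\|_{L^1}\le C|e|$. The uniform density on a ball is an example. We fix an open ball $D$, of diameter $R$, that contains all points within distance $1$ of the support.

The positions $X=(x_1,\dots,x_N)$ are independent with density $\rho$. The Green's matrix $A=A(X)$ is
\[
A_{jl}=g(x_j,x_l)\quad(j\ne l),\qquad A_{jj}=0,\qquad
g(x,y)=\frac{e^{ik|x-y|}}{k|x-y|}.
\]
It is complex symmetric, which expresses reciprocity. We let
\[
k\to\infty,\qquad b_k:=N/k^2\to b\in(0,\infty).
\]
A resonant scatterer has cross section $4\pi/k^2$, so $b$ is proportional to the optical thickness. We write $\mu_k$ for the empirical distribution of the eigenvalues of $A$, and $\nu_{k,z}$ for that of the singular values of $A-z$.

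Constants $C,c>0$ may depend on $\rho$, $b$ and $z$, but those that appear as exponents are absolute. We write $\langle\cdot\rangle$ for the average over directions $\theta\in S^2$, and $\Im B=(B-B^*)/2i$ for a matrix $B$.

\subsection{The limit law}\label{sec:law}

Given $z\in\C$ and $0<\eta\le1$, we look for a bounded function $a(x,\theta)\ge0$ on $D\times S^2$ that vanishes on rays entering $D$ and satisfies
\begin{equation}\label{eq:T}
\begin{gathered}
\theta\cdot\nabla_x a=\frac{2\pi b\rho}{\Delta}\Big[(\eta+\sigma)(1-a^2)+2(\Im z+\omega)\,a\Big],\\
\sigma=\Big\langle\frac{2a}{1+a\check a}\Big\rangle,\qquad
\omega=\Big\langle\frac{2a\check a}{1+a\check a}\Big\rangle,\qquad
\Delta=(\eta+\sigma)^2+|z+i\omega|^2 .
\end{gathered}
\end{equation}
Here $\check a(x,\theta)=a(x,-\theta)$.

\begin{theorem}[Limit law of the eigenvalues]\label{thm}
There is a deterministic probability measure $\mu$ on $\C$ such that $\mu_k\to\mu$ weakly in probability. It is determined as follows. For $\Re z\neq0$ and $0<\eta\le1$, problem \eqref{eq:T} has exactly one solution. There is a unique probability measure $\nu_z$ on $[0,\infty)$ with
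\begin{equation}\label{eq:nu}
\int\frac{\eta\,d\nu_z(s)}{s^2+\eta^2}=\int\rho\,\frac{\eta+\sigma}{\Delta}\,dx,\qquad 0<\eta\le1 .
\end{equation}
For almost every $z$,
\[
\int\log|\lambda-z|\,d\mu(\lambda)=\cL(z):=\int\log s\,d\nu_z(s).
\]
\end{theorem}

In other words, $2\pi\mu$ is the Laplacian of $\cL$. Since \eqref{eq:T} involves $\Re z$ only through its square, $\mu$ is symmetric about the imaginary axis. It is supported in $\Im\lambda\ge-1$, because $I+\Im A$ is positive semidefinite.

To interpret \eqref{eq:T}, linearize it at $a=0$ with $\eta=0$. This gives
\[
\theta\cdot\nabla a=4\pi b\rho|z|^{-2}\big(\langle a\rangle+a\Im z\big),
\]
the radiative transfer equation for scatterers of polarizability $1/z$. These scatterers amplify when $\Im z>-1$.

\section{The singular values}\label{sec:sv}

Throughout this section $z$ is fixed with $\Re z\ne0$. We express the problem in terms of a Kirchhoff image in section~\ref{sec:image} and show in section~\ref{sec:psf} that this image is nearly deterministic. Its mean is computed in section~\ref{sec:eff}. Section~\ref{sec:svproof} completes the proof of the following result.

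\begin{proposition}[Limit law of the singular values]\label{prop:sv}
Problem \eqref{eq:T} has exactly one solution, and $\nu_{k,z}$ converges weakly in probability to a measure $\nu_z$ satisfying \eqref{eq:nu}. Moreover there is an absolute constant $c_0\in(0,1)$ such that, for large $k$,
\begin{equation}\label{eq:wegner}
\E\,\nu_{k,z}([0,\eta])\le C\eta,\qquad k^{-c_0}\le\eta\le1 .
\end{equation}
\end{proposition}

\subsection{The returning field as a Kirchhoff image}\label{sec:image}

Let $m_k(\eta)=\int\eta(s^2+\eta^2)^{-1}d\nu_{k,z}(s)$. Moving, adding or deleting a scatterer is a perturbation of bounded rank, so it changes $Nm_k$ by at most $C/\eta$. Hence $\operatorname{Var}m_k\le C/(N\eta^2)$. For the same reason, replacing $X$ by a Poisson process of intensity $N\rho$ changes $\E m_k$ by $O(N^{-1/2}/\eta)$, if we keep the normalization $1/N$. We make this replacement for the rest of the section, and call $N'$ the number of points.

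Let $0<h<1/4$. Take a smooth $\chi:\R\to[0,1]$ that is supported in $[h,R+1]$, equals $1$ on $[2h,R]$, has total variation $2$, and satisfies $|\chi^{(n)}|\le C_nh^{-n}$. Set $g_h(x,y)=g(x,y)\chi(|x-y|)$ and let $A_h$ be the corresponding matrix. We have $\E\|A-A_h\|_{\rm HS}^2\le CNh$. So replacing $A$ by $A_h$ changes $\E m_k$ by $O(h^{1/2}\eta^{-2})$.

From now on $\Xi$ denotes any quantity bounded by $C(\eta h)^{-C}$. We assume that $\eta$, $h$, and a smoothing length $\varepsilon<1/2$ used below, all exceed a sufficiently small negative power of $k$. Define
\[
\bZ=\begin{pmatrix}i\eta&z\\ \bar z&i\eta\end{pmatrix},\qquad
\bg=\begin{pmatrix}0&g_h\\ \bar g_h&0\end{pmatrix},\qquad
\bR=\big(\bZ\delta_{jl}-\bg(x_j,x_l)\big)_{j,l}^{-1}.
\]
Then $\|\bR\|\le1/\eta$ and $\Im\bR\le0$. With $\bg_x$ the block column $(\bg(x_j,x))_j$, put
\[
\cG(x,y)=\bg(x,y)+\bg_x^*\bR\,\bg_y,\qquad
\Sigma(x)=\cG(x,x),\qquad \bT(x)=(\bZ-\Sigma(x))^{-1}.
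\]
Thus $\Sigma(x)=\bg_x^*\bR\,\bg_x$ is the Kirchhoff image of the response matrix $\bR$, with the cloud as the array.

We have $\|\bT\|\le1/\eta$ and $|\bg_x|^2\le\Xi N'/N$. Block inversion, together with $A_h^\top=A_h$, shows that $\Sigma$ and $\bT$ have the form
\begin{equation}\label{eq:form}
\begin{pmatrix}-iu&\zeta\\ \bar\zeta&-iu\end{pmatrix},\qquad u\ge0,\quad\zeta\in\C .
\end{equation}
It also shows that $\cG(x,y)^*=-J\cG(y,x)J$ with $J=\operatorname{diag}(1,-1)$, so $|\cG(x,y)|=|\cG(y,x)|$.

If a scatterer is added at $w$, Schur's formula gives for the new quantities
\begin{equation}\label{eq:schur}
\begin{gathered}
\bR^+_{ww}=\bT(w),\qquad(\bR^+\bg^+_y)_w=\bT(w)\cG(w,y),\\
\Sigma^+(x)-\Sigma(x)=\cG(x,w)\bT(w)\cG(w,x).
\end{gathered}
\end{equation}
We use three standard facts about a functional $F$ of a Poisson process of intensity $\lambda$ \cite[Chapters 4, 18, 19]{LP}. Write $D_wF$ for the change in $F$ caused by adding $w$.
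\begin{itemize}
\item Mecke's formula: $\E\sum_jF(x_j,X\setminus x_j)=\int\E F(w,X)\,\lambda(dw)$.
\item The Poincar\'e inequality: $\operatorname{Var}F\le\int\E|D_wF|^2\lambda(dw)$.
\item The derivative of $\E F$ with respect to $\lambda$ in the direction $\lambda'$ is $\int\E D_wF\,\lambda'(dw)$.
\end{itemize}
Mecke's formula and the reductions above give
\begin{equation}\label{eq:m}
\E m_k(\eta)=i\int\rho\,\E\bT_{11}\,dx+O\big(h^{1/2}\eta^{-2}+N^{-1/2}\eta^{-1}\big).
\end{equation}

\subsection{The point spread function of the cloud}\label{sec:psf}

The point spread function is
\[
\cH(y,y')=\sum_j\overline{g_h(x_j,y)}\,g_h(x_j,y').
\]
The next lemma is our counterpart of the decay estimate in \cite{CGV}.

\begin{lemma}\label{lem:psf}
Outside an event whose probability is smaller than any power of $1/k$, we have $N'\le2N$ and
\[
|\cH(y,y')|\le\Xi k^{-1/12}\quad\text{for all }y,y'\in D\text{ with }|y-y'|\ge k^{-5/6}.
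\]
\end{lemma}

\begin{proof}
Let $d=|y-y'|$. For a point $w$ use the coordinates $t=|w-y|$, $s=|w-y'|$ and the angle $\phi$ about the line through $y$ and $y'$. Then $dw=(ts/d)\,dt\,ds\,d\phi$ and
\[
\E\cH(y,y')=\frac{b_k}{d}\iint\!\!\int_{|t-d|}^{t+d}e^{ik(s-t)}\chi(t)\chi(s)\rho(w)\,ds\,dt\,d\phi .
\]
Mollifying $\rho$ at scale $k^{-1/12}$ changes this by at most $\Xi k^{-1/12}$. For fixed $t$ and $\phi$, the point $w$ runs along a half circle of bounded length. So after mollification the amplitude has variation $O(k^{1/12})$ in $s$. An integration by parts in $s$ bounds the integral by $Ck^{1/12}/(kd)\le Ck^{-1/12}$.

Each term of $\cH$ is at most $\Xi/k^2$. By Bernstein's inequality, $|\cH-\E\cH|\le k^{-1/2}$ except with probability $Ce^{-k/\Xi}$. When $N'\le2N$, the function $\cH$ has a Lipschitz constant polynomial in $k$. A union bound over a net of polynomial size completes the proof.
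\end{proof}

Set $\bar\Sigma=\E\Sigma$ and $\tau=(\bZ-\bar\Sigma)^{-1}$.

\begin{lemma}\label{lem:self}
For $x\in D$ and $|e|\le1/2$,
\begin{align}
N\int\rho(y)\,\E|\cG(x,y)|^2dy&\le\Xi,\label{eq:L2}\\
\E|\Sigma(x)-\bar\Sigma(x)|^2&\le\Xi k^{-1/12},\label{eq:var}\\
\|(\rho\tau)(\cdot+e)-\rho\tau\|_{L^1}&\le\Xi|e|.\label{eq:reg}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:schur}, $|\cG(y,x)|\le\Xi(1+N'/N)|(\bR^+\bg_x^+)_y|$. By Mecke's formula the left side of \eqref{eq:L2} is at most $\Xi\,\E[(1+N'/N)^2|\bR\bg_x|^2]\le\Xi$. This argument applies to any probability density supported in $D$.

For \eqref{eq:var}, the Poincar\'e inequality and \eqref{eq:schur} reduce us to bounding $N\int\rho(y)\E|\cG(y,x)|^4dy$. We may work on the good event of lemma~\ref{lem:psf}. Up to conjugation, each entry of $\bg_y^*\bR\bg_x$ is an image $I(y)=\sum_j\overline{g_h(x_j,y)}v_j$ with $|v|\le\Xi$.

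Let $\epsilon_1=\Xi k^{-1/12}\ge k^{-1/12}$ be the bound in that lemma. Suppose that $|I|^2>2\epsilon_1|v|^2$ at $n$ points of $D$ that are $k^{-5/6}$ apart. The matrix of values of $\cH$ at these points has norm at most $\Xi+n\epsilon_1$. Hence $2n\epsilon_1\le\Xi+n\epsilon_1$, and $n\le\Xi k^{1/12}$.

It follows that $|\cG(y,x)|^2\le\Xi k^{-1/12}$ for $y$ outside a set of volume $\Xi k^{1/12-5/2}$. On that set $|\cG|\le\Xi$. Together with \eqref{eq:L2} this bounds the fourth moment by $\Xi(k^{-1/12}+k^{-5/12})$.

For \eqref{eq:reg}, note that $\bar\Sigma(x+e)$ is the value at $x$ of the mean image for the density $\rho_1=\rho(\cdot+e)$. Interpolate with $\rho_t=(1-t)\rho+t\rho_1$. The derivative formula and \eqref{eq:schur} give
\[
|\bar\Sigma(x+e)-\bar\Sigma(x)|\le\frac N\eta\int_0^1\!\!\int|\rho_1-\rho|(w)\,\E_t|\cG(x,w)|^2\,dw\,dt .
\]
Integrate in $x$ against $\min(\rho,\rho_1)\le\rho_t$ and use \eqref{eq:L2} for $\rho_t$. The result is at most $\Xi\|\rho_1-\rho\|_{L^1}$, which implies \eqref{eq:reg}.
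\end{proof}

\subsection{The effective medium}\label{sec:eff}

Call a $2\times2$ matrix function $\bV$ supported in $D$ {\em admissible} if $-\Im\bV\ge c\eta\bV^*\bV$. Let $K$ be a compact self-adjoint operator. If $f-K\bV f=\varphi$, then pairing with $\bV f$ and taking imaginary parts gives $c\eta\|\bV f\|\le\|\varphi\|$. By the Fredholm alternative $1-K\bV$ is invertible, and
\begin{equation}\label{eq:diss}
\|\bV(1-K\bV)^{-1}\|\le C/\eta,\qquad \Im\big[\bV(1-K\bV)^{-1}\big]\le0 .
\end{equation}

We use this for two operators. The first is the operator $\bK$ on $L^2(D;\C^2)$ with kernel $k^2\bg$. The second acts on the chord $\{t:x+t\theta\in D\}$, as convolution with $\pi\kappa$, where
\[
\kappa(t)=\begin{pmatrix}0&2i\,1_{t>0}\\-2i\,1_{t<0}&0\end{pmatrix}.
\]
On this chord let $\Gamma$ solve $\Gamma=\kappa+\pi\kappa*(\bV\Gamma)$, and define
\[
\cS[\bV](x)=\big\langle(\Gamma-\kappa)(0)\big\rangle=\Big\langle\pi\int\kappa(t)^*\bV(x+t\theta)\Gamma(t)\,dt\Big\rangle .
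\]
By \eqref{eq:diss}, $\Im\cS\le0$, and both $\cS$ and $\Gamma$ are bounded by $C/\eta$. The resolvent identity then gives, for admissible $\bV$ and $\bV'$,
\begin{equation}\label{eq:lip}
\|\cS[\bV]-\cS[\bV']\|_{L^1(D)}\le C\eta^{-C}\|\bV-\bV'\|_{L^1}.
\end{equation}

\begin{lemma}\label{lem:ric}
Let $\bV$ be admissible and of the form \eqref{eq:form}. Let $a$ solve
\begin{equation}\label{eq:ric}
\theta\cdot\nabla a=2\pi\big[u(1-a^2)+2a\Im\zeta\big],
\end{equation}
with $a=0$ on entering rays. Then $a$ is bounded and nonnegative. With $\sigma$ and $\omega$ defined from $a$ as in \eqref{eq:T},
\[
\cS[\bV]=\begin{pmatrix}-i\sigma&-i\omega\\ i\omega&-i\sigma\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
The right side of \eqref{eq:ric} is nonnegative at $a=0$ and is at most $2\pi(u+2|\zeta|a)$ for $a\ge0$. This proves the first claim.

For $t\neq0$, each column $(f_1,f_2)$ of $\Gamma$ satisfies
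\[
f_1'=2\pi(i\bar\zeta f_1+uf_2),\qquad f_2'=2\pi(uf_1+i\zeta f_2).
\]
Also $f_1=0$ at the left end of the chord and $f_2=0$ at the right end. Therefore $f_1=af_2$ for $t<0$, and $f_2=-\check af_1$ for $t>0$.

In the first column, $f_1$ is continuous at $0$ and $f_2$ jumps by $2i$. Solving these conditions, the first column of $(\Gamma-\kappa)(0)$ is $(-2ia,\,2ia\check a)/(1+a\check a)$. In the second column $f_2$ is continuous and $f_1$ jumps by $2i$, which gives $(-2ia\check a,\,-2i\check a)/(1+a\check a)$. Averaging over $\theta$ proves the formula.
\end{proof}

The next lemma says that at high frequency the effective medium acts separately along each line.

\begin{lemma}\label{lem:wkb}
We have $\|\bK\|\le C$. Let $\bV$ be admissible and compactly supported in $D$, with derivatives of order $n$ bounded by $C_n\eta^{-1}\varepsilon^{-n}$. Then $\cG_0(\cdot,y)=(1-\bK\bV)^{-1}\bg(\cdot,y)$ satisfies
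\[
\int_D|\cG_0(y,y)-\cS[\bV](y)|\,dy\le Ch^{1/2}\eta^{-C}+\Xi\varepsilon^{-C}k^{-1}.
\]
\end{lemma}

The proof is in appendix~\ref{app}.

We now take $\bV$ to be the mollification of $b_k\rho\tau$ at scale $\varepsilon$. It has the form \eqref{eq:form}. It is admissible, because $-\Im\tau\ge\eta\tau^*\tau$ and the admissibility condition is convex. By \eqref{eq:reg}, $\|\bV-b_k\rho\tau\|_{L^1}\le\Xi\varepsilon$.

\begin{lemma}\label{lem:sc}
For this choice of $\bV$,
\[
\int\rho\,|\bar\Sigma-\cS[\bV]|\,dx\le Ch^{1/2}\eta^{-C}+\Xi\big(\varepsilon^{1/2}+k^{-1/24}+\varepsilon^{-C}k^{-1}\big).
\]
\end{lemma}

\begin{proof}
By definition $\cG(x,y)=\bg(x,y)+\sum_j\bg(x,x_j)(\bR\bg_y)_j$. Mecke's formula and \eqref{eq:schur} give
\[
\E\cG(\cdot,y)=\bg(\cdot,y)+\bK\big[\bV\,\E\cG(\cdot,y)+\mathcal E(\cdot,y)\big],
\]
where $\mathcal E(w,y)=\E[(b_k\rho\bT-\bV)(w)\,\cG(w,y)]$. The Cauchy--Schwarz inequality and lemma~\ref{lem:self} yield
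\[
\iint|\mathcal E(w,y)|^2\rho(y)\,dw\,dy\le\Xi\,(k^{-1/12}+\varepsilon)\,k^{-2}.
\]
Now $\E\cG-\cG_0=\bK(1-\bV\bK)^{-1}\mathcal E$. Each row of the kernel of $\bK$ has $L^2$ norm at most $Ck$. By \eqref{eq:diss},
\[
|\bar\Sigma(y)-\cG_0(y,y)|\le Ck\eta^{-1}\|\mathcal E(\cdot,y)\|_{L^2}.
\]
Integrate against $\rho$ and apply lemma~\ref{lem:wkb}.
\end{proof}

\subsection{Proof of proposition~\ref{prop:sv}}\label{sec:svproof}

By \eqref{eq:var} and lemma~\ref{lem:sc}, we may replace $\E\bT$ in \eqref{eq:m} by $(\bZ-\cS[\bV])^{-1}$. The error is bounded by the right side of lemma~\ref{lem:sc}, with larger constants. By lemma~\ref{lem:ric},
\begin{equation}\label{eq:inv}
(\bZ-\cS[\bV])^{-1}=\frac1\Delta\begin{pmatrix}-i(\eta+\sigma)&z+i\omega\\ \bar z-i\omega&-i(\eta+\sigma)\end{pmatrix}.
\end{equation}
Since $\omega$ is real, $(\eta+\sigma)/\Delta\le1/(2|\Re z|)$.

Choose $h=\eta^{C_1}/8$ and then $\varepsilon=(\eta h)^{C_2}$, with $C_1$ and $C_2$ large. For $c_0$ small and $\eta\ge k^{-c_0}$ all the errors are bounded, so $\E m_k(\eta)\le C$. This proves \eqref{eq:wegner}, because $\nu_{k,z}([0,\eta])\le2\eta\,m_k(\eta)$.

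Next fix $\eta$. Let $\Omega$ be the open ball of radius $1/\eta$ about $-i/\eta$ in $L^\infty(D;\C^{2\times2})$. Its elements satisfy $-\Im\tau\ge\frac\eta2\tau^*\tau$, so the map
\[
\Phi(\tau)=(\bZ-\cS[b\rho\tau])^{-1}
\]
is holomorphic on $\Omega$. We have $-\Im\Phi\ge\eta\Phi^*\Phi$ and $\|\Phi^{-1}\|\le C/\eta$. Hence
\[
(\Phi+i/\eta)^*(\Phi+i/\eta)\le\eta^{-2}-\Phi^*\Phi\le\eta^{-2}-c\eta^2 .
\]
So $\Phi$ maps $\Omega$ into a smaller concentric ball. By the Earle--Hamilton theorem \cite{EH}, $\Phi$ has a unique fixed point $\tau_*$, and its iterates converge to $\tau_*$ uniformly on $\Omega$.

The iterates of $\bZ^{-1}$ have the form \eqref{eq:form}, so $\tau_*$ has this form too. By lemma~\ref{lem:ric} and \eqref{eq:inv}, fixed points of this form correspond exactly to solutions of \eqref{eq:T}. This proves existence and uniqueness for \eqref{eq:T}.

The function $\tau=(\bZ-\bar\Sigma)^{-1}$ lies in $\Omega$. By lemma~\ref{lem:sc} and \eqref{eq:lip}, $\tau-\Phi(\tau)$ tends to zero in $L^1(\rho)$ when we let $k\to\infty$, then $\varepsilon\to0$, then $h\to0$. By \eqref{eq:lip}, $\Phi$ is Lipschitz in $L^1(\rho)$, so $\tau-\Phi^n(\tau)$ also tends to zero for each $n$. Letting $n\to\infty$ gives $\tau\to\tau_*$.

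Thus $m_k(\eta)$ converges in probability to the right side of \eqref{eq:nu}. Finally $\E\int s^2d\nu_{k,z}\le C$, and a measure on $[0,\infty)$ is determined by its transform \eqref{eq:nu} on an interval. The convergence of $\nu_{k,z}$ follows. \qed

\section{The determinant}\label{sec:det}

It remains to show that the singular values below $k^{-c_0}$ contribute little to the determinant. We state this in section~\ref{sec:reg}. Section~\ref{sec:beams} bounds the rank of the Green function from below, and section~\ref{sec:null} uses that bound to exclude persistent null vectors. The proof is completed in section~\ref{sec:detproof}. Throughout, $k$ is large and the number of points is exactly $N$.

\subsection{Regular configurations}\label{sec:reg}

Set
\[
\gamma=\min\Big(\frac{c_0}{24},\frac1{100}\Big),\quad L=k^{2\gamma},\quad \ell=(L^2/N)^{1/3},\quad r_0=k^{-10},\quad r_1=k^{-14}.
\]
We call $X\in D^N$ {\em regular} if the following hold.
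\begin{itemize}
\item[(R1)] All mutual distances are at least $k^{-2}$.
\item[(R2)] At most $k^{7/4}$ points have a neighbor within distance $k^{-5/6}$.
\item[(R3)] Every cylinder of length $10\ell$ and radius $10\ell/L$ contains at most $\log^2k$ points.
\end{itemize}
The random configuration is regular with probability tending to one. Indeed, the expected numbers of pairs closer than $k^{-2}$ and $k^{-5/6}$ are $O(k^{-2})$ and $O(k^{3/2})$. For (R3), each cylinder lies in one of polynomially many slightly larger cylinders, and each of these contains $O(1)$ points on average.

\begin{proposition}[Small singular values are negligible]\label{prop:det}
Fix $z_0\in\C$. Let $X$ be regular, and suppose that at most $k^{2-c_0/2}$ of the singular values $s_i$ of $A(X)-z_0$ are below $k^{-c_0}$. Put
\[
U=\sum_i\log\max(s_i,k^{-c_0}).
\]
Let $(X',z')$ be uniform in the cube of half side $2r_0$ centered at $(X,z_0)$ in $\R^{3N}\times\R^2$. Then with probability at least $1-1/k$,
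\[
\big|\log|\det(A(X')-z')|-U\big|\le k^{2-\gamma/2}.
\]
\end{proposition}

The displacement here is so small that $X'$ and $X$ will have almost the same law. It is a device in the proof and does not change the model.

We continue $g$ analytically by writing $|x-y|=\sqrt{(x-y)\cdot(x-y)}$. By (R1), the symmetric matrix $M(p)=A(X')-z'$ is holomorphic in $p=(X',z')$ on the polydisc of radius $200r_0$ about $p_0=(X,z_0)$. There $|g|\le Ck$ and $|\nabla g|\le Ck^3$, so
\begin{equation}\label{eq:Mb}
\|M(p)\|\le k^4,\qquad\|M(p)-M(p_0)\|\le k^{-4}.
\end{equation}

We use Cartan's estimate in the following form \cite[Chapter I, Theorem 11]{Lev}. Let $\varphi$ be holomorphic on $|w|\le20$, with $|\varphi|\le1$ there and $|\varphi(w_0)|\ge e^{-F}$ at some $|w_0|\le1$. Then for $0<\epsilon<1$,
\begin{equation}\label{eq:cartan}
|\varphi(w)|\ge\exp\big(-CF\log(2/\epsilon)\big)
\end{equation}
for all $|w|\le2$ outside a union of discs whose radii sum to at most $\epsilon$. In particular, $|\varphi|\ge e^{-CF}$ on some circle about $0$ of radius between $1$ and $2$.

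\subsection{The rank of the Green function}\label{sec:beams}

The next lemma shows that, near any large set of scatterers, $g$ is not close to a kernel of rank $N$.

\begin{lemma}\label{lem:rank}
Let $X$ be regular, let $X^*\in\C^{3N}$ be within $r_0$ of $X$ in each coordinate, and let $S$ be a set of at least $k^{2-\gamma}/\log^2k$ indices. There are $j_i,l_i\in S$ and $\theta_i\in S^2$, for $1\le i\le2N$, with $j_i\ne l_{i'}$ for all $i,i'$, that have the following property.

Let $\mathcal C_i,\mathcal C_i'\subset\C$ be any circles about $0$ with radii in $[k^{-15},k^{-14}]$. Then there are no continuous functions $f_i:\mathcal C_i\to\C^N$ and $\psi_i:\mathcal C_i'\to\C^N$ such that
\begin{equation}\label{eq:lowrank}
\big|g(x^*_{j_i}+w\theta_i,\;x^*_{l_{i'}}+w'\theta_{i'})-f_i(w)\cdot\psi_{i'}(w')\big|\le\exp(-k^{5\gamma})
\end{equation}
for all $i,i'$ and all $w\in\mathcal C_i$, $w'\in\mathcal C'_{i'}$.
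\end{lemma}

\begin{proof}
{\em Choice of the pairs.} Remove from $S$ the points counted in (R2), which leaves at least half of it. Cover $D$ by $O(N/L^2)$ grid cubes of side $\ell$. By the Cauchy--Schwarz inequality, the number of ordered pairs $(j,l)$ of distinct points of $S$ that share a cube is at least
\[
c|S|^2L^2/N-|S|\ge cNk^{2\gamma}/\log^4k .
\]
Split $S$ into receivers and sources so that at least a quarter of these pairs have a receiver $j$ and a source $l$. The direction $\theta$ of a pair is the unit vector from $x_l$ to $x_j$. At least a sixth of the remaining pairs satisfy $\theta\cdot e\ge1/\sqrt3$ for one signed coordinate vector $e$. Keep only those, and order the layers of cubes by their height along $e$.

Let $n_{ii'}$ be the unit vector from $x_{l_{i'}}$ to $x_{j_i}$. Say that pair $i'$ {\em reaches} pair $i$ if $n_{ii'}$ makes an angle less than $1/L$ with both $\theta_i$ and $\theta_{i'}$. In that case $n_{ii'}\cdot e>1/2$, so the layer of $i$ is not below that of $i'$.

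If the two layers coincide, then $|x_{j_i}-x_{l_{i'}}|\le2\ell$. Both points of pair $i$ then lie in the cylinder of (R3) centered at $x_{l_{i'}}$ with axis $\theta_{i'}$. So each pair reaches at most $\log^4k$ pairs in its own layer. A greedy selection leaves $cNk^{2\gamma}/\log^8k$ pairs, none of which reaches another in the same layer. We keep $2N$ of them.

{\em Beams.} Let $T=L^2\log^2k$. Denote by $G_{ii'}(w,w')$ the value of $g$ in \eqref{eq:lowrank}, and let $d_{ii'}=|x_{j_i}-x_{l_{i'}}|\ge k^{-5/6}$. For $|w|,|w'|\le3T/k$, the complex distance in $G_{ii'}$ equals
\[
d_{ii'}+w\,\theta_i\cdot n_{ii'}-w'\theta_{i'}\cdot n_{ii'}+o(1/k),
\]
because $T^2k^{-1/6}\to0$. Thus $|G_{ii'}|\le Ce^{6T}$ there. The matrix $B$ with entries $B_{ii'}=e^{-2T}G_{ii'}(-\mathrm iT/k,\,\mathrm iT/k)$, where $\mathrm i=\sqrt{-1}$, satisfies
\[
|B_{ii'}|=\frac{1+o(1)}{kd_{ii'}}\exp\big(-T(2-\theta_i\cdot n_{ii'}-\theta_{i'}\cdot n_{ii'})\big).
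\]
All entries of $B$ are bounded, and its diagonal entries have modulus at least $c/k$. If $i'$ does not reach $i$, then $|B_{ii'}|\le C\exp(-\frac13\log^2k)$.

Deleting these last entries leaves a triangular matrix. Its determinant is at least $(c/k)^{2N}$ in modulus and its norm is at most $CN$. Its $(N+1)$st largest singular value is therefore at least $(c/k)^2/(CN)$. Consequently
\begin{equation}\label{eq:sN}
s_{N+1}(B)\ge ck^{-4}.
\end{equation}

{\em Conclusion.} Replace $G_{ii'}$ by its Taylor polynomial of degree $\lceil10T\rceil$ in each variable. This changes $B_{ii'}$ by at most $Ce^{6T}3^{-10T}\le Ce^{-T}$.

By Cauchy's formula, the new entry is the integral of $G_{ii'}$ against a product of two complex measures. One is on $\mathcal C_i$ and depends only on $i$; the other is on $\mathcal C'_{i'}$ and depends only on $i'$. Each has total variation at most $k^{CT}$.

If \eqref{eq:lowrank} held, $B$ would be entrywise within $Ce^{-T}+k^{CT}\exp(-k^{5\gamma})$ of a matrix of rank at most $N$. Since $T\log k=k^{4\gamma}\log^3k$, this contradicts \eqref{eq:sN}.
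\end{proof}

\subsection{Null vectors do not survive displacements}\label{sec:null}

\begin{lemma}\label{lem:null}
Let $X$ be regular and let $p^*=(X^*,z^*)$ be within $r_0$ of $p_0$ in each coordinate. Let $1\le d\le N$, $K\ge k^{6\gamma}$ and $dK\ge k^{2-\gamma}$. There is no holomorphic $N\times d$ matrix $V$ on the closed polydisc of radius $r_1$ about $p^*$ with all of the following properties:
\begin{itemize}
\item the entries of $V$ are bounded by $3$;
\item $V(p^*)$ contains a $d\times d$ identity submatrix;
\item the entries of $MV$ are bounded by $3e^{-K}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $V$ exists. Let $c_1>0$ be a small absolute constant, to be fixed in step 3. Any fixed power of $k$ is less than $e^{c_1K/2}$ for large $k$.

{\em Step 1: the null vectors occupy many scatterers.} Freeze the positions at $X^*$ and let $V_j(z)$ be row $j$ of $V$. Put
\[
S_0=\Big\{j:\ \max_{|z-z^*|\le r_1/2}|V_j(z)|\ge e^{-c_1K}\Big\}.
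\]
For $|z-z^*|\le k^{-20}$, Cauchy's estimate gives $\|V(z)-V(z^*)\|\le1/2$. So the submatrix $V_{S_0}$, which contains the identity rows, has all its singular values at least $1/2$. We also have $\|M_{S_0S_0}V_{S_0}\|\le k^Ce^{-c_1K}$. Hence $M_{S_0S_0}$ has $d$ singular values below $e^{-c_1K/2}$, and
\[
|\det M_{S_0S_0}(z)|\le e^{-c_1dK/2}\,k^{4|S_0|}.
\]
Up to sign this determinant is a monic polynomial of degree $|S_0|$ in $z$. Its maximum on the disc is therefore at least $k^{-20|S_0|}$. We conclude that $|S_0|\ge c_1dK/(48\log k)$.

For $j\in S_0$, the function $\log(k^2/|V_j|)$ is nonnegative and superharmonic. It is at most $2c_1K$ at some point with $|z-z^*|\le r_1/2$. By Poisson's inequality, its mean on $|z-z^*|=r_1$ is at most $6c_1K$. Averaging over $j$, we find a point $z$ on this circle such that $|V_j(z)|\ge e^{-12c_1K}$ for all $j$ in a set $S$ of at least $|S_0|/2$ indices. We fix this $z$ from now on.

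A uniformly random unit vector $\xi\in\C^d$ satisfies $|V_j\xi|^2\ge N^{-3}|V_j|^2$ for all $j\in S$ with positive probability. With such a $\xi$, the vector $v=V\xi$ is holomorphic in the positions and
\[
|v|\le k^C,\qquad|Mv|\le k^Ce^{-K},\qquad|v_j(X^*)|\ge e^{-13c_1K}\quad(j\in S).
\]
Moreover $|S|\ge k^{2-\gamma}/\log^2k$.

{\em Step 2: moving two scatterers.} Fix $j\ne l$ in $S$, and let $x,y\in\C^3$ be within $r_1$ of $x_j^*,x_l^*$ in each coordinate. Consider four configurations. Number $0$ is $X^*$. In number $1$ we move $j$ to $x$, in number $2$ we move $l$ to $y$, and in number $3$ we move both. The corresponding matrices are
\[
M_0,\quad M_1=M_0+E_j,\quad M_2=M_0+E_l,\quad M_3=M_0+E_j+E_l+t(e_je_l^\top+e_le_j^\top),
\]
where $E_j=e_j\mathsf p^\top+\mathsf pe_j^\top$ and $E_l=e_l\mathsf q^\top+\mathsf qe_l^\top$. Here
\begin{gather*}
\mathsf p_i=g(x,x_i^*)-g(x_j^*,x_i^*)\ \ (i\ne j),\qquad
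\mathsf q_i=g(y,x_i^*)-g(x_l^*,x_i^*)\ \ (i\ne l),\\
\mathsf p_j=\mathsf q_l=0,\qquad
t=g(x,y)-g(x,x_l^*)-g(x_j^*,y)+g(x_j^*,x_l^*).
\end{gather*}
Let $v^n$ be the value of $v$ in configuration $n$, and set
\[
\alpha_n=v^n_j,\qquad\beta_n=v^n_l,\qquad P_n=\mathsf p\cdot v^n,\qquad Q_n=\mathsf q\cdot v^n .
\]
Write $\equiv$ for equality up to $O(k^Ce^{-K})$. The matrices are symmetric, so $v^n\cdot(M_n-M_{n'})v^{n'}\equiv0$. The six pairs $(n,n')$ give
\begin{align*}
&\text{(a)}\quad\alpha_0P_1+\alpha_1P_0\equiv0,\\
&\text{(b)}\quad\beta_0Q_2+\beta_2Q_0\equiv0,\\
&\text{(c)}\quad\alpha_1P_2+\alpha_2P_1\equiv\beta_1Q_2+\beta_2Q_1,\\
&\text{(d)}\quad\beta_1Q_3+\beta_3Q_1+t(\alpha_1\beta_3+\alpha_3\beta_1)\equiv0,\\
&\text{(e)}\quad\alpha_2P_3+\alpha_3P_2+t(\alpha_2\beta_3+\alpha_3\beta_2)\equiv0,\\
&\text{(f)}\quad\alpha_0P_3+\alpha_3P_0+\beta_0Q_3+\beta_3Q_0+t(\alpha_0\beta_3+\alpha_3\beta_0)\equiv0.
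\end{align*}
Define
\begin{gather*}
Y=\alpha_0(P_2+t\beta_2)-\alpha_2P_0,\\
Y'=\beta_0Q_3+\beta_3Q_0+t\alpha_3\beta_0,\qquad
Y''=\beta_0Q_1-\beta_1Q_0+t\alpha_1\beta_0 .
\end{gather*}
Relations (e) and (f) give $\alpha_3Y\equiv\alpha_2Y'$. Relation (d) gives $\beta_1Y'\equiv-\beta_3Y''$. Relations (a), (b) and (c) give $\alpha_0\beta_2Y''\equiv\alpha_1\beta_0Y$. Combining these,
\[
WY\equiv0,\qquad W=\alpha_0\alpha_3\beta_1\beta_2+\alpha_1\alpha_2\beta_0\beta_3 .
\]
At $(x,y)=(x_j^*,x_l^*)$ the four vectors coincide, so $|W|=2|\alpha_0\beta_0|^2\ge e^{-52c_1K}$ there.

Now let $(x,y)$ be within $r_1/20$ of this point. Restrict $W$ to the complex line through the two points, parametrized so that they correspond to $0$ and $1$. Cartan's estimate gives a circle of radius between $1$ and $2$ on which $|W|\ge e^{-Cc_1K}$. The maximum principle for $Y$ then gives
\begin{equation}\label{eq:Y}
|Y(x,y)|\le e^{-(1-Cc_1)K}.
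\end{equation}

{\em Step 3: the Green function has low rank.} Row $j$ of $M_2v^2\equiv0$ and the definitions of $\mathsf p$ and $t$ show that
\[
P_2+t\beta_2\equiv g(x,y)\beta_2+\sum_{i\ne j,l}g(x,x_i^*)v_i^2-z\alpha_2 .
\]
Define $f(x)\in\C^N$ by $f_i=-g(x,x_i^*)$ for $i\neq j$ and $f_j=z+P_0/\alpha_0$. Define $\psi(y)\in\C^N$ by $\psi_i=v_i^2/\beta_2$ for $i\ne l$ and $\psi_l=0$. The vector $f$ depends only on $j$ and $x$, and the vector $\psi$ depends only on $l$ and $y$. By \eqref{eq:Y},
\[
|g(x,y)-f(x)\cdot\psi(y)|\le e^{-(1-Cc_1)K}/|\beta_2(y)| .
\]
Apply this to the pairs given by lemma~\ref{lem:rank} for the set $S$. Take each $\mathcal C_i$ of radius $r_1/20$. By Cartan's estimate we can choose $\mathcal C_i'$, of radius between $r_1/40$ and $r_1/20$, so that $|\beta_2|\ge e^{-Cc_1K}$ for $y\in x^*_{l_i}+\mathcal C_i'\theta_i$. For $c_1$ small, the error is then at most $e^{-K/2}\le\exp(-k^{5\gamma})$. This contradicts lemma~\ref{lem:rank}.
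\end{proof}

\subsection{Proof of proposition~\ref{prop:det}}\label{sec:detproof}

We first find one complex point where the determinant is large. Let $m_d(r)$ be the largest modulus of a minor of order $N-d$ of $M$ on the closed polydisc of radius $r$ about $p_0$. Put
\[
w_d=\max_{0\le r\le r_0}m_d(r)\,e^{-r/r_1}.
\]
Let $d_0$ be the number of $s_i$ below $k^{-c_0}$. The squared moduli of the minors of order $N-d_0$ of $M(p_0)$ sum to at least the squared product of its $N-d_0$ largest singular values. Hence $w_{d_0}\ge e^UN^{-d_0}$.

We claim that for $1\le d\le d_0$,
\begin{equation}\label{eq:step}
w_{d-1}\ge e^{-K_d}w_d,\qquad K_d=\max(k^{6\gamma},\,k^{2-\gamma}/d).
\end{equation}
We argue by descending induction on $d$. Since $\sum_{d\le d_0}K_d\le Ck^{2-\gamma}\log k$, we may assume that $w_d\ge e^{-k^3}$. Also $m_d\le e^{k^3}$ by \eqref{eq:Mb}. So a maximizing radius $r^*$ satisfies $r^*\le2k^3r_1<r_0-r_1$. By the definition of $w_d$ and $w_{d-1}$,
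\[
m_d(r^*+r_1)\le3\,m_d(r^*),\qquad m_{d-1}(r^*+r_1)\le3\,\frac{w_{d-1}}{w_d}\,m_d(r^*).
\]

Choose a point $p^*$, rows $I$ and columns $J$ with $|\det M_{IJ}(p^*)|=m_d(r^*)$. For each $n\notin J$, form the vector supported on $J\cup\{n\}$ whose entries are the signed maximal minors of $M_{I,J\cup\{n\}}(p)$. Divide it by $\pm\det M_{IJ}(p^*)$, with the sign that makes entry $n$ equal to $1$ at $p^*$. These $d$ vectors are the columns of a holomorphic matrix $V$.

By Laplace expansion, each entry of $MV$ is either zero or a minor of order $N-d+1$ divided by $\pm\det M_{IJ}(p^*)$. If \eqref{eq:step} failed, $V$ would have the three properties in lemma~\ref{lem:null}. This proves the claim.

Let $\varphi=\frac12e^{-U}\det M$. By \eqref{eq:Mb}, $|\varphi|\le1$ on the polydisc of radius $200r_0$. By \eqref{eq:step}, $|\varphi|\ge e^{-F}$ at some point within $r_0$ of $p_0$, where $F=Ck^{2-\gamma}\log k$.

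We now pass to real points. Regard $\Re z$ and $\Im z$ as two variables, both complexified, so that there are $n=3N+2$ variables. Write the point just found as $p_0+p'+ip''$, with $p'$ and $p''$ real. Apply \eqref{eq:cartan} to $w\mapsto\varphi(p_0+p'+wp'')$. This gives a real point $p_1$ in the cube of half side $2r_0$ with $|\varphi(p_1)|\ge e^{-CF}$.

Apply \eqref{eq:cartan} again on each segment from $p_1$ to the boundary of the cube, with $\epsilon=1/(2nk)$. We obtain $|\varphi|\ge e^{-CF\log k}$ outside a subset of relative length $1/(nk)$. In polar coordinates about $p_1$ the radial weight on such a segment is $nt^{n-1}dt\le n\,dt$. So the exceptional set has relative volume at most $1/k$. Since $CF\log k\le k^{2-\gamma/2}$, the proposition follows. \qed

\section{Proof of the limit law}\label{sec:proof}

Fix $z_0$ with $\Re z_0\ne0$, and let $U$ be as in proposition~\ref{prop:det}. For $k^{-c_0}\le\eta\le1$, estimate \eqref{eq:wegner} gives
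\[
0\le\E\Big[\int\log\max(s,\eta)\,d\nu_{k,z_0}-\frac UN\Big]
=\int_{k^{-c_0}}^\eta\E\,\nu_{k,z_0}([0,s])\,\frac{ds}s\le C\eta .
\]
The second moments of $\nu_{k,z_0}$ are bounded in expectation. So proposition~\ref{prop:sv} implies that $\cL(z_0)$ is finite and that $U/N\to\cL(z_0)$ in probability. By \eqref{eq:wegner} and Markov's inequality, the hypotheses of proposition~\ref{prop:det} hold with probability tending to one. Thus
\[
\frac1N\log|\det(A(X')-z')|\to\cL(z_0)\quad\text{in probability}.
\]

The total variation distance between the laws of $X'$ and $X$ is at most $CNr_0\to0$, and $z'$ is independent of $X'$. We may therefore replace $X'$ by $X$. Let
\[
u_k(z)=\frac1N\log|\det(A(X)-z)|=\int\log|\lambda-z|\,d\mu_k(\lambda).
\]
Integrate over $z_0$ in a bounded set $\mathcal B$. The function $\cL$ is measurable, and translations are continuous for convergence in measure. It follows that $u_k\to\cL$ in measure, for the product of the probability and Lebesgue measure on $\mathcal B$.

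By Schur's inequality, $\E\int|\lambda|^2d\mu_k\le\E\|A\|_{\rm HS}^2/N\le C$. This bounds $\E\int_{\mathcal B}|u_k|^2$, so the convergence also holds in $L^1$. For a smooth compactly supported function $\phi$,
\[
\int\phi\,d\mu_k=\frac1{2\pi}\int u_k\,\nabla^2\phi\ \longrightarrow\ \frac1{2\pi}\int\cL\,\nabla^2\phi\qquad\text{in probability}.
\]
The moment bound also gives tightness. Hence $\mu=\nabla^2\cL/2\pi$ is a probability measure, and $\mu_k\to\mu$ weakly in probability.

Finally, the map $\lambda\mapsto\log|\lambda-\cdot|$ is continuous into $L^1(\mathcal B)$ and grows logarithmically. So $u_k$ also converges to the logarithmic potential of $\mu$, which must equal $\cL$ almost everywhere. The remaining assertions of theorem~\ref{thm} are contained in proposition~\ref{prop:sv}. \qed

\section{Summary and future work}\label{sec:future}

The eigenvalues of the random Green's matrix have a deterministic limit law at every optical thickness, and this law is determined by the transport problem \eqref{eq:T}. The decay of the point spread function of the cloud gives the singular values down to a polynomial scale. Reciprocity and the high rank of the Green function control the rest.

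The theorem concerns the bulk of the spectrum. It says nothing about a vanishing fraction of eigenvalues, such as the proximity resonances of close pairs. We have not determined the support of $\mu$. The linearization of \eqref{eq:T} suggests that its boundary is the lasing threshold of the radiative transfer equation with gain, but we have not proved this.

We also treated only scalar waves. For the dyadic Green function used in \cite{CGV}, each scatterer carries three unknowns, and the algebra in step 2 of lemma~\ref{lem:null} would need a matrix version.

\appendix

\section{Proof of lemma~\ref{lem:wkb}}\label{app}

Convolution with $k^2g_h$ has the Fourier multiplier
\[
\frac{4\pi k}{|\xi|}\int\chi(r)e^{ikr}\sin(|\xi|r)\,dr .
\]
An integration by parts bounds it by $4\pi\int(r|\chi'|+\chi)\,dr\le C$. Thus $\|\bK\|\le C$.

Let $\kappa_h$ be obtained from $\kappa$ by replacing $1_{\pm t>0}$ with $\chi(\pm t)$. For $|x|=r$ we have $2i\langle e^{ik\theta\cdot x}\chi(\theta\cdot x)\rangle=(i/r)\int_0^re^{ikt}\chi(t)\,dt$. Two integrations by parts give
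\begin{equation}\label{eq:plane}
\bg(x,y)=\big\langle e^{ik\theta\cdot(x-y)}\kappa_h(\theta\cdot(x-y))\big\rangle+O(\Xi k^{-2}).
\end{equation}

Next let $\varphi$ be smooth and compactly supported in $D$. Integrating by parts twice in the variable $\theta\cdot n$, we get for $h\le r\le R+1$
\begin{multline*}
\int_{S^2}e^{-ikr\theta\cdot n}\varphi(x-rn)\,dn\\
=\frac{2\pi i}{kr}\big[e^{-ikr}\varphi(x-r\theta)-e^{ikr}\varphi(x+r\theta)\big]+O\big((kr)^{-2}\|\varphi\|_{C^4}\big).
\end{multline*}
Multiply by $kr\chi(r)e^{ikr}$ and integrate in $r$. The second term in brackets oscillates like $e^{2ikr}$ and contributes $O(\Xi\|\varphi\|_{C^4}/k)$. The conjugate entry of $\bg$ is treated in the same way. We obtain, uniformly on $D$,
\begin{equation}\label{eq:wkb}
\bK(e^{ik\theta\cdot x}\varphi)=e^{ik\theta\cdot x}\,\pi\int\kappa_h(r)\varphi(x-r\theta)\,dr+O(\Xi\|\varphi\|_{C^4}/k).
\end{equation}

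For $\theta\in S^2$ and $s\in\R$, let $\Psi_{\theta,s}$ solve, on every chord of direction $\theta$,
\[
\Psi_{\theta,s}(x)=\kappa_h(\theta\cdot x-s)+\pi\int\kappa_h(r)(\bV\Psi_{\theta,s})(x-r\theta)\,dr .
\]
By \eqref{eq:diss}, the solution operator of this equation has norm at most $C/\eta$ on bounded functions. Differentiating the equation repeatedly shows that the derivatives of $\Psi$ in $(x,s)$ up to order five are at most $\Xi\varepsilon^{-C}$. By \eqref{eq:wkb} and \eqref{eq:diss},
\[
(1-\bK\bV)^{-1}\big[e^{ik\theta\cdot x}\kappa_h(\theta\cdot x-s)\big]=e^{ik\theta\cdot x}\Psi_{\theta,s}+\mathsf e_{\theta,s},
\]
where $\mathsf e_{\theta,s}$ and $\partial_s\mathsf e_{\theta,s}$ have $L^2(D)$ norms at most $\Xi\varepsilon^{-C}/k$. By Sobolev's inequality in $s$, the same bound holds for the $L^2(D)$ norm of $y\mapsto\mathsf e_{\theta,\theta\cdot y}(y)$.

Now insert \eqref{eq:plane} in the definition of $\cG_0$. The rows of the kernel of $\bK$ have $L^2$ norm $O(k)$, so the remainder in \eqref{eq:plane} contributes $O(\Xi/k)$ pointwise. Therefore
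\[
\int_D\big|\cG_0(y,y)-\langle\Psi_{\theta,\theta\cdot y}(y)\rangle\big|\,dy\le\Xi\varepsilon^{-C}/k .
\]

Since $\kappa_h(0)=0$, the average $\langle\Psi_{\theta,\theta\cdot y}(y)\rangle$ is $\cS[\bV](y)$ with $\kappa$ replaced by $\kappa_h$. On $[-R,R]$ the two kernels differ by $O(h^{1/2})$ in $L^2$, and on a chord their convolution operators differ by $O(h)$ in norm. By \eqref{eq:diss} and the resolvent identity, the replacement changes $\cS[\bV]$ by at most $Ch^{1/2}\eta^{-C}$. \qed

\end{document}
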